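\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{theoA}{Theorem \ref{teo-lattice}}
\newtheorem*{theoB}{Theorem \ref{teo-bound}}
\newtheorem*{theoC}{Theorem \ref{teo-ER}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Absolute continuity of the Lee--Yang measure\\ for disordered Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the limiting distribution of the Lee--Yang zeros of the random-bond Ising ferromagnet on $\Z^d$, $d\ge2$, has a density at every temperature, provided the law of the couplings has an absolutely continuous component, however small. If some couplings vanish, the same holds for the contribution of the infinite cluster. For bounded couplings with a bounded density we obtain an estimate of Wegner type: the density of zeros is locally bounded away from the points $\pm1$. We also treat a purely discrete disorder, the Erd\H os--R\'enyi graph of fixed mean degree with constant coupling. There the finite components produce atoms, the giant component produces a density, and there is no singular continuous part. The proofs rest on a Harnack inequality for the local distributions of zeros. It is combined with an average over the couplings of one cube in the first case, and with a uniform control of Fourier tails along a tree in the second. On $\Z^d$, $d\ge 2$, a density was previously known for constant coupling at very low temperature \cite{BBCKK}.
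\end{abstract}

\section{Introduction}

In 1952 Lee and Yang \cite{LY} related the phase transitions of the Ising ferromagnet to the zeros of its partition function in the complex magnetic field. Let $G=(V,E)$ be a finite graph with couplings $J_e\ge0$, in which the inverse temperature is included, and let $\tau_e=\tanh J_e$. Up to a positive factor, the partition function in the field $h$ is
\begin{equation}\label{Z}
Z=\sum_{\sigma\in\{-1,1\}^V}\ \prod_{e=uv\in E}(1+\tau_e\sigma_u\sigma_v)\prod_{v\in V}e^{h\sigma_v}.
\end{equation}
Then $e^{-h|V|}Z$ is a polynomial of degree $|V|$ in $z=e^{-2h}$, and all its zeros lie on the unit circle $\T$. We denote by $\mu_G$ their normalized counting measure. The thermodynamic limit $\mu$ of these measures is the \emph{Lee--Yang measure}. It determines the magnetization through
\begin{equation}\label{magn}
m(z)=\int_\T\frac{\zeta+z}{\zeta-z}\dd\mu(\zeta),\qquad |z|<1 .
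\end{equation}

The theory is commonly phrased in terms of a density of zeros, but the existence of this density has been proved in few cases (see the discussions in \cite{BLR,CHJR}). They include the chain \cite{LY}, the Curie--Weiss model \cite{Ka} and the diamond hierarchical lattice \cite{BLR}. For the lattice $\Z^d$, $d\ge2$, with constant coupling, it follows at very low temperature from the work of Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK}. Absolute continuity is not a general property of ferromagnets: Chio, He, Ji and Roeder \cite{CHJR} showed that it fails on the Cayley tree at every positive temperature.

The same question arises for disordered ferromagnets, where the density of zeros is the basic object in the description of Griffiths singularities \cite{Gr,BH}. On diluted trees the support of the zeros has been studied rigorously \cite{BM}, and the density has been computed by the cavity method \cite{LSS,MMNOS}. To our knowledge, its existence has not been proved either for random couplings on $\Z^d$, $d\ge2$, or for the Erd\H os--R\'enyi graph.

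For random Schr\"odinger operators the corresponding statement is Wegner's estimate \cite{We}. Its proof uses the fact that every eigenvalue increases with the potential, at speeds which add up to one. Lee--Yang zeros can move in either direction when a coupling increases, and no such sum rule is at hand. Moreover, the description of the zeros by a local operator, which exists for the chain \cite{DMY}, is not available in higher dimension.

We work instead with the probability measure $\mu_u$ which represents, as in \eqref{magn}, the magnetization of a single vertex $u$. We consider two models, and in both of them
\begin{equation}\label{split}
\mu=\E\,\mu_o=\mu^{\rm fin}+\mu^\infty,\qquad
\mu^\infty=\E\big[\mu_o\,;\ \text{the cluster of $o$ is infinite}\big].
\end{equation}
Here $o$ is the root of the limiting graph, and clusters are formed by the edges with $J_e>0$. The circle theorem implies the Harnack inequality
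\begin{equation}\label{harnack}
\tau_e\,\mu_v\le\mu_u,\qquad e=uv .
\end{equation}
Hence all local measures of a cluster have the same null sets, and it is enough to find in each infinite cluster \emph{one} vertex at which the disorder has a smoothing effect.

In the first model the graphs are the cubes $\{-n,\dots,n\}^d$, and the couplings are independent copies of a random variable $J$ with values in $[0,\infty)$.

\begin{theo}\label{teo-lattice}
Let $d\ge2$, and assume that the law of $J$ has a nonzero absolutely continuous component. Then $\mu^\infty$ is absolutely continuous. In particular, if $J>0$ almost surely, the Lee--Yang measure $\mu$ is absolutely continuous.
\end{theo}

The hypothesis is unchanged when $J$ is multiplied by a positive constant, so the conclusion holds at all temperatures, the critical one included. The disorder may be arbitrarily weak. For example, $J$ may equal $\beta$ with probability $1-\varepsilon$ and be uniform on $[\beta,\beta+\varepsilon]$ otherwise. For regular laws we have a quantitative statement.

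\begin{theo}\label{teo-bound}
Let $d\ge2$, and assume that $\tanh J$ has a bounded density. Then for every $\gamma>0$ there is $C>0$ such that the density $\rho$ of $\mu$ satisfies
\[
\rho(\zeta)\le C\,|\im\zeta|^{-1-\gamma}\qquad\text{for almost every }\zeta\in\T .
\]
\end{theo}

This applies at all temperatures to any bounded $J$ with a bounded density. Both theorems are proved in Section \ref{sec-lattice}, by means of the averaging estimate of Section \ref{sec-average}.

In the second model the graph is the Erd\H os--R\'enyi graph $G(n,c/n)$ and all couplings are equal. Let $s(c)$ be the largest solution of $s=1-e^{-cs}$, that is, the asymptotic fraction of vertices in the giant component.

\begin{theo}\label{teo-ER}
Let $c>0$ and $J>0$. The Lee--Yang measure of $G(n,c/n)$ with constant coupling $J$ is the sum of a purely atomic measure of mass $1-s(c)$ and an absolutely continuous measure of mass $s(c)$.
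\end{theo}

Here there is no continuous parameter to average over. We write an approximate density of zeros as the density of a random angle, which obeys a nonlinear convolution recursion on a tree. In Section \ref{sec-tree} we prove that the Fourier coefficients in this recursion tend to zero at infinity, uniformly in the height of the tree. A splitting of frequencies from kinetic theory, due to Carlen, Gabetta and Toscani \cite{CGT} and used here in the form of \cite[Section 6]{FPTT}, turns this into a uniform Sobolev bound. Theorem \ref{teo-ER} is deduced in Section \ref{sec-ER}.

Our results do not cover $\Z^d$ with constant coupling. This and other open cases are discussed in Section \ref{sec-open}.

\section{Preliminary results}\label{sec-prel}

Edges with $J_e=0$ are regarded as absent. We use the circle theorem in the following form.

\begin{theo}[Lee--Yang \cite{LY}]\label{teo-LY}
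Replace $e^{h\sigma_v}$ in \eqref{Z} by $e^{h_v\sigma_v}$. If $\re h_v>0$ for every $v$, the resulting sum is not zero.
\end{theo}

For $S\subset V$, let $Z[S]$ be the sum \eqref{Z} restricted to the configurations with $\sigma=1$ on $S$, and write $Z[u]=Z[\{u\}]$. Freezing a spin to $1$ deletes the vertex and adds $J_e$ to the field at the other end of each incident edge $e$. Thus Theorem \ref{teo-LY} also holds in the presence of frozen spins.

\begin{lem}\label{pin}
Let $\re h\ge0$ and $S\subset V$.
\begin{enumerate}
\item[(a)] The sum \eqref{Z}, restricted to any prescribed values of the spins in $S$, has modulus at most $|Z[S]|$.
\item[(b)] If an edge $e$ joins $S$ to a vertex $v\notin S$, then
\[
(1-e^{-2J_e})\,|Z[S\cup\{v\}]|\le|Z[S]|\le(1+e^{-2J_e})\,|Z[S\cup\{v\}]| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By continuity we may assume $\re h>0$.

(a) Let $A\subset S$ be the set where the prescribed value is $-1$. Freeze $S\setminus A$ to $1$, and give an extra weight $y$ to each negative spin in $A$. The resulting polynomial in $y$ has no zero in $|y|\le1$. Its coefficient of degree $|A|$ is therefore not larger in modulus than its constant term $Z[S]$.

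(b) When $S$ is frozen, the real part of the field at $v$ exceeds $J_e$. Hence
\[
Z[S\cup\{v\}]+y\,\big(Z[S]-Z[S\cup\{v\}]\big)\ne0\qquad\text{for }|y|\le e^{2J_e},
\]
which gives both inequalities.
\end{proof}

Since $\tau_e=(1-e^{-2J_e})/(1+e^{-2J_e})$, part (b) yields
\begin{equation}\label{chain}
|Z[u]|\ge\tau_e|Z[v]|\quad\text{for }e=uv,\qquad\qquad |Z[u]|\ge c_S|Z[S]| .
\end{equation}
In the second inequality $S$ is a connected set containing $u$, and $c_S$ is the product of the $\tau_e$ over a spanning tree of $S$. As $Z[V]\ne0$, part (b) also shows that on a connected graph $Z[S]\neq0$ for $\re h\ge0$ and every nonempty $S$. This last fact is known, see \cite{BLR}.

\subsection*{The local measures}

The magnetization at $u$ is
\[
m_u(z)=\frac{2Z[u]}{Z}-1=\frac{1-R_u}{1+R_u},\qquad R_u=\frac{Z-Z[u]}{Z[u]} .
\]
By Lemma \ref{pin} and the Schwarz lemma, $|R_u|\le|z|$ in the unit disc. So $\re m_u>0$ and $m_u(0)=1$, and there is a unique probability measure $\mu_u$ on $\T$ such that
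\[
m_u(z)=\int_\T\frac{\zeta+z}{\zeta-z}\dd\mu_u(\zeta).
\]
From $\sum_um_u=\partial_h\log Z$ we get $\mu_G=|V|^{-1}\sum_u\mu_u$.

The measure $\mu_u$ depends only on the cluster of $u$, so let $G$ be connected. The poles of $m_u$ are simple, and $Z[u]$ does not vanish for $\re h=0$. It follows that the zeros of $Z$ are simple (compare \cite{SS}), and that at each zero $\zeta$
\begin{equation}\label{weight}
\mu_u(\{\zeta\})=\frac{2|Z[u]|}{|\partial_hZ|}.
\end{equation}
Together with \eqref{chain}, this proves \eqref{harnack} for finite graphs.

As for other graph polynomials \cite{CF}, the moments are local. Precisely, the Taylor coefficients of $m_u$ up to order $k$ depend only on the ball of radius $k$ around $u$, including its couplings and its frozen spins. Indeed, decomposing according to the connected set $A$ of negative spins that contains $u$, we have
\[
\frac{1-m_u}2=\sum_{A\ni u}z^{|A|}\Big(\prod_{e\text{ leaving }A}e^{-2J_e}\Big)\frac{Z[A\cup\partial A]}{Z},
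\]
where $\partial A$ is the outer vertex boundary. The last ratio is a product of factors $(1+m_v)/2$, computed with additional frozen spins, at vertices $v$ within distance $|A|$ of $u$. The claim follows by induction on $k$.

On a locally finite infinite graph we can therefore define $\mu_u$ as the weak limit along any exhaustion, with or without frozen spins on the boundary. Inequality \eqref{harnack} passes to the limit.

Locality also gives \eqref{split}. For the cubes of $\Z^d$, the ergodic theorem shows that $\mu_G\to\E\mu_o$ weakly almost surely, where $o$ is the origin. The graph $G(n,c/n)$ converges locally in probability to the Galton--Watson tree with Poisson offspring of mean $c$ \cite[Chapter 2]{vdH}. So $\mu_G\to\E\mu_o$ weakly in probability, where $o$ is the root of this tree.

\begin{lem}\label{atoms}
In both models, $\mu^\infty$ has no atoms.
\end{lem}

\begin{proof}
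Fix $\zeta\in\T$. We first show that in any locally finite graph, for every finite connected set $S$,
\begin{equation}\label{one}
\sum_{v\in S}\mu_v(\{\zeta\})\le1 .
\end{equation}
Take a finite subgraph containing $S$ and its edges, and let $z=r\zeta$ with $0<r<1$. Give an extra weight $y$ to each negative spin in $S$. By Theorem \ref{teo-LY} the partition function becomes $Z[S]\prod_{i=1}^{|S|}(1-a_iy)$ with $|a_i|\le r$. Differentiating at $y=1$, and using \eqref{chain} for some $u\in S$, we find
\[
\sum_{v\in S}m_v=\sum_i\frac{1+a_i}{1-a_i},\qquad
\prod_i|1-a_i|=\frac{|1+R_u|\,|Z[u]|}{|Z[S]|}\ge c_S(1-r).
\]
Each factor $|1-a_i|$ is at most $2$. Hence all of them but one are at least $(2^{-|S|}c_S(1-r))^{1/2}$, and
\[
\Big|\sum_{v\in S}m_v(r\zeta)\Big|\le\frac{1+r}{1-r}+\frac{C_S}{\sqrt{1-r}} .
\]
This bound passes to the infinite graph. Multiplying by $(1-r)/(1+r)$ and letting $r\to1$ gives \eqref{one}.

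If $\mu_o(\{\zeta\})>0$, then by \eqref{one} the function $v\mapsto\mu_v(\{\zeta\})$ attains its maximum over the cluster of $o$ on a finite nonempty set. Let each vertex of such a cluster send a unit mass, equally divided, to this set. If the cluster is infinite, some vertex receives infinite mass. Both limiting graphs are unimodular \cite{AL}, which means that the expected mass received by $o$ equals the expected mass sent by $o$. Hence $\mu_o(\{\zeta\})=0$ almost surely when the cluster of $o$ is infinite.
\end{proof}

\section{An averaging estimate}\label{sec-average}

In this section we average $\mu_u$ over the couplings inside the cube $B=u+\{-2,\dots,2\}^d$, $d\geq 2$, and keep all other couplings fixed. We denote by $E(B)$ the set of edges with both ends in $B$, and by $N$ its cardinality.

\begin{prop}\label{cube}
Let $G$ be a finite subgraph of $\Z^d$ containing $B$ and $E(B)$. Let the couplings outside $E(B)$ be fixed, and let the $\tau_e$, $e\in E(B)$, be independent, with densities bounded by $K$. Then for every $\gamma>0$ the restriction of $\E\mu_u$ to $\T\setminus\{\pm1\}$ has a density bounded by $C(d,\gamma)K^N|\im\zeta|^{-1-\gamma}$.
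\end{prop}

For imaginary $h$ the partition function is a real polynomial in the $\tau_e$, affine in each of them. We have to bound by a multiple of $\varepsilon$ the volume of the set where its modulus is less than $\varepsilon$. For a general multi-affine polynomial this is false, as the example $x_1x_2$ shows, and the next lemma gives a sufficient condition.

If $W$ is a set of variables, we write $|P|_W$ for the Euclidean norm of the vector of coefficients of $P$, regarded as a polynomial in $W$. This is a function of the remaining variables.

\begin{lem}\label{affine}
Let $P$ be a real multi-affine polynomial in $x_1,\dots,x_N$ with coefficients bounded by $M$. Let $2\le k\le N$ and $W=\{x_1,\dots,x_k\}$. Assume that the polynomials
\[
D_j=P\,\partial_1\partial_jP-\partial_1P\,\partial_jP,\qquad j=2,\dots,k,
\]
satisfy $\max_{[0,1]^N}|D_j|\ge b>0$. Then for all $\gamma>0$ and $\varepsilon>0$
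\[
\int_{[0,1]^N}|P|_W\,\one_{\{|P|<\varepsilon\}}\dd x\le C(N,M,\gamma)\,b^{-\gamma}\varepsilon .
\]
\end{lem}

The proof is elementary and is given in the Appendix.

\begin{rem}
The condition $D_j\not\equiv0$ prevents $x_1$ and $x_j$ from lying in different factors of $P$. Lemma \ref{affine} is thus a quantitative relative of two known facts. Irreducible multi-affine polynomials have rational singularities \cite{BMW}, and flat maps whose fibres have rational singularities send smooth compactly supported measures to measures with continuous density \cite{AA,Re}.
\end{rem}

\begin{proof}[Proof of Proposition \ref{cube}]
Almost surely $\tau_e\in(0,1)$ for all $e\in E(B)$. Replacing $G$ by the cluster of $u$, we may assume that $G$ is connected. Put $h=i\theta$ and $\zeta=e^{-2i\theta}$, and assume $|\im\zeta|=|\sin2\theta|\neq0$. By spin-flip symmetry, $Z$ is real. Below, $c$ and $C$ depend only on $d$ and $\gamma$.

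\medskip\noindent\emph{Step I: normalization.} For $\xi\in\{-1,1\}^B$, let $\Phi(\xi)$ be the sum \eqref{Z} computed with $\tau_e=0$ on $E(B)$ and with $\sigma=\xi$ on $B$. Then
\[
Z=\sum_\xi\Phi(\xi)\prod_{e=vw\in E(B)}(1+\tau_e\xi_v\xi_w).
\]
Let $\Phi_+=|\Phi(1,\dots,1)|$. It is positive because $Z[B]\ne0$, and $|\Phi(\xi)|\le\Phi_+$ by Lemma \ref{pin}(a). So $P=Z/\Phi_+$ is a real multi-affine polynomial in $(\tau_e)_{e\in E(B)}$ with coefficients bounded by $2^{|B|}$.

\medskip\noindent\emph{Step II: the edges at one vertex.} Let $w$ be a vertex of any finite graph, and let $W(w)$ be the set of variables of the edges at $w$. Write $Z[w]=e^{i\theta}\sum_{A\subset W(w)}f_A\tau^A$, where $\tau^A$ is the product of the variables in $A$. Adding the terms with $\sigma_w=-1$ gives
\[
Z=\sum_{A\subset W(w)}\big(e^{i\theta}+(-1)^{|A|}e^{-i\theta}\big)f_A\tau^A .
\]
Both $2|\cos\theta|$ and $2|\sin\theta|$ are at least $|\sin2\theta|$. If $w$ has degree at most $2d$, the Cauchy--Schwarz inequality yields
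\begin{equation}\label{star}
|Z|_{W(w)}\ge2^{-d}\,|\sin2\theta|\,|Z[w]| .
\end{equation}

\medskip\noindent\emph{Step III: non-degeneracy.} Let $v_1,\dots,v_{2d}$ be the neighbours of $u$, and let $x_j$ be the variable of the edge $uv_j$. Fix $j\ge2$ and put $Y=\{u,v_1,v_j\}$. Every edge that meets $Y$ belongs to $E(B)$. Set the variables of these edges to zero, except $x_1$ and $x_j$. Then $Z=Z_YZ'$, where $Z'$ is the partition function of $G$ with $Y$ deleted, and
\[
Z_Y=8\cos\theta\,\big(\cos^2\theta-(x_1+x_j+x_1x_j)\sin^2\theta\big).
\]
At these values of the variables we obtain
\begin{equation}\label{Dj}
D_j=-16\,(\sin2\theta)^2\,(Z'/\Phi_+)^2 .
\end{equation}

Since $d\ge2$, the vertex $u$ has a neighbour $w\notin Y$. Moreover $B\setminus Y$ is connected: the outer layer of $B$ is connected, and every other vertex of $B$ except $u$ is adjacent to it. Give the value $1/2$ to the variables of the edges inside $B\setminus Y$. By \eqref{chain},
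\[
|Z'[w]|\ge2^{-|B|}\,|Z'[B\setminus Y]|\ge2^{-|B|}\,\Phi_+ .
\]
Now apply \eqref{star} to $Z'$ at $w$. All edges at $w$ lie in $E(B)$, and the maximum of a multi-affine polynomial on the unit cube is comparable to the norm of its coefficients. So the variables at $w$ can be chosen in $[0,1]$ in such a way that $|Z'|\ge c\,|\sin2\theta|\,\Phi_+$. By \eqref{Dj},
\[
\max_{[0,1]^N}|D_j|\ge c\,(\sin2\theta)^4,\qquad j=2,\dots,2d .
\]

\medskip\noindent\emph{Step IV: counting the zeros.} We use \eqref{star} at $u$, and then Lemma \ref{affine} with $W=W(u)$, $\gamma/4$ in place of $\gamma$, and $\varepsilon/\Phi_+$ in place of $\varepsilon$. This gives, for every $\varepsilon>0$,
\begin{equation}\label{small}
\frac1\varepsilon\,\E\big[\,|Z[u]|\,\one_{\{|Z|<\varepsilon\}}\big]\le CK^N|\sin2\theta|^{-1-\gamma}.
\end{equation}
Let $\chi\ge0$ be continuous with compact support in $\T\setminus\{\pm1\}$. The zeros of $Z$ are simple, so \eqref{weight} gives the Kac--Rice representation
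\[
\int_\T\chi\dd\mu_u=\lim_{\varepsilon\to0}\frac1\varepsilon\int_0^\pi\chi(e^{-2i\theta})\,|Z[u]|\,\one_{\{|Z|<\varepsilon\}}\dd\theta .
\]
The proposition follows from Fatou's lemma, Fubini's theorem and \eqref{small}.
\end{proof}

The bound does not depend on $G$. By weak convergence, Proposition \ref{cube} therefore holds also for $G=\Z^d$.

\section{Existence of the density on the lattice}\label{sec-lattice}

We start with regular couplings.

\begin{theoB}
Let $d\ge2$, and assume that $\tanh J$ has a bounded density. Then for every $\gamma>0$ there is $C>0$ such that the density $\rho$ of $\mu$ satisfies $\rho(\zeta)\le C|\im\zeta|^{-1-\gamma}$ for almost every $\zeta\in\T$.
\end{theoB}

\begin{proof}
Condition on the couplings outside the cube around the origin and apply Proposition \ref{cube}. This gives the density and its bound on $\T\setminus\{\pm1\}$. Since $J>0$ almost surely, $\mu=\mu^\infty$, and by Lemma \ref{atoms} there is no mass at $\pm1$.
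\end{proof}

In the general case, the Harnack inequality carries the conclusion from rare cubes to the whole infinite cluster.

\begin{theoA}
Let $d\ge2$, and assume that the law of $J$ has a nonzero absolutely continuous component. Then $\mu^\infty$ is absolutely continuous. In particular, if $J>0$ almost surely, the Lee--Yang measure $\mu$ is absolutely continuous.
\end{theoA}

\begin{proof}
The law of $\tanh J$ can be written as $p\nu_1+(1-p)\nu_2$, where $p>0$, $\nu_1$ and $\nu_2$ are probability measures, and $\nu_1$ has a bounded density. Mark the edges independently with probability $p$. Draw $\tau_e$ from $\nu_1$ on marked edges and from $\nu_2$ on the others. Call a vertex $u$ \emph{good} if all edges of the cube $u+\{-2,\dots,2\}^d$ are marked.

If the cluster of the origin is infinite, it almost surely contains a good vertex. To see this, reveal the edges inside $\Lambda_n=\{-n,\dots,n\}^d$. Suppose that they connect the origin to a vertex $x$ on a face of $\Lambda_n$ with outer normal $\mathbf n$. The cube centred at $x+3\mathbf n$ is disjoint from $\Lambda_n$ and contains $x+\mathbf n$. With conditional probability $p^{N+1}$, its edges and the edge from $x$ to $x+\mathbf n$ are all marked. In that case $x+3\mathbf n$ is a good vertex of the cluster. L\'evy's zero-one law gives the claim.

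Let $F\subset\T\setminus\{\pm1\}$ be a Borel set of Lebesgue measure zero. Conditioning on the marks and on the couplings outside the cube around $u$, Proposition \ref{cube} gives $\E[\mu_u(F);\,u\text{ is good}]=0$. So, almost surely, $\mu_u(F)=0$ for every good $u$. Applying \eqref{harnack} along a path, we get $\mu_o(F)=0$ almost surely when the cluster of $o$ is infinite. Thus $\mu^\infty(F)=0$. Finally $\mu^\infty(\{\pm1\})=0$ by Lemma \ref{atoms}.
\end{proof}

\section{Uniform regularity on a tree}\label{sec-tree}

From now on the coupling $J>0$ is constant, and we put $t=e^{-2J}$ and $\tau=\tanh J$. Angles belong to $\R/2\pi\Z$, and $\|x\|$ is the distance from $x$ to $0$. Define
\[
\varphi(R)=\frac{R+t}{1+tR},\qquad e^{i\psi(x)}=\varphi(e^{ix}).
\]

We call \emph{M\"obius map} the action $g$ on angles of an automorphism $\tilde g$ of the unit disc, and we set $\lambda(g)=(1-|\tilde g(0)|)/(1+|\tilde g(0)|)$. There is an angle $x_g$ such that $g'(x_g+2y)=\lambda(g)/(\sin^2y+\lambda(g)^2\cos^2y)$. Consequently
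\begin{equation}\label{mob}
\min g'=\lambda(g),\qquad \max g'=\frac1{\lambda(g)},\qquad g'(x)\le\frac{\pi^2\lambda(g)}{\|x-x_g\|^2}.
\end{equation}
Note that $\lambda(\psi)=\tau$. If $U$ is a uniform angle and $k\in\Z\setminus\{0\}$, the mean value property gives
\begin{equation}\label{unif}
\big|\E e^{ikg(U)}\big|=|\tilde g(0)|^{|k|}\le e^{-2\lambda(g)|k|}.
\end{equation}

\subsection*{The recursion}

Fix an integer $L\ge1$ and numbers $q>0$ and $\varrho\in(0,1)$. An \emph{$L$-tree} of height $n\ge0$ is a finite rooted tree with the following properties. Its terminal vertices are all at depth $n$, and every other vertex has one or two children. Among any $L$ consecutive non-terminal vertices on a descending path, at least one has two children.

On such a tree, let the $X_v$ at terminal vertices be independent uniform angles, and at the other vertices put
\begin{equation}\label{rec}
X_v=\alpha_v+\delta\,\ell_v+\sum_{w\text{ child of }v}\psi(X_w).
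\end{equation}
Here the $\alpha_v$ are deterministic angles. The $\ell_v$ are Poisson variables of mean $q$, independent of each other and of the terminal angles. The angle $\delta$ satisfies
\begin{equation}\label{delta}
\|\delta\|\ge\varrho,\qquad\|2\delta\|\ge\varrho .
\end{equation}
Let $\NN$ be the family of all laws of the variable $X$ at the root, as the height, the tree, the $\alpha_v$ and $\delta$ vary. The law of every $X_v$ belongs to $\NN$. In this section constants may depend on $J,L,q,\varrho$, but not on the member of $\NN$.

We shall repeatedly \emph{descend} the tree. At a vertex $v$ we reveal $\ell_v$ and the value at the second child, if there is one, and we move to the first child $w$. Then $X_v=a+\psi(X_w)$, where $a$ is known and $X_w$ is independent of what has been revealed. After $j$ steps from the root, $X=g_j(X_{v_j})$ with a known M\"obius map $g_j$. By \eqref{mob}, each step multiplies $\lambda$ by a factor in $[\tau,1/\tau]$.

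\begin{lem}\label{diffuse}
The function $Q(r)=\sup_{\NN}\sup_x\Pro(\|X-x\|\le r)$ tends to zero as $r\to0$.
\end{lem}

This is proved in the Appendix. The next lemma bounds the Fourier coefficients away from $1$, also after a strong contraction of the circle.

\begin{lem}\label{gap}
There is $c_0>0$ such that $|\E e^{ikg(X)}|\le1-c_0$ for every law in $\NN$, every M\"obius map $g$ and every integer $k$ with $|k|\lambda(g)\ge1$.
\end{lem}

\begin{proof}
Put $r=\tau\varrho/4$ and $\kappa=r^2/(2\pi^3)$. Descend the tree, writing $g(X)=g_j(X_{v_j})$. Stop at the first $j$ for which $|k|\lambda(g_j)\le\kappa$ or $v_j$ has depth at least $n-1$. At that moment $|k|\lambda(g_j)\ge\tau\kappa$. It suffices to bound the conditional expectation given the revealed variables.

\medskip\noindent\emph{Case I: $v_j$ has depth at least $n-1$.} After at most one more step we reach a uniform angle, and \eqref{unif} gives the bound $e^{-2\tau^2\kappa}$.

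\medskip\noindent\emph{Case II: $v=v_j$ and its first child $w$ are not terminal.} Then $\tau\kappa\le|k|\lambda(g_j)\le\kappa$. Condition on everything except $\ell_v$ and $\ell_w$, so that
\[
X_v=a+\delta\ell_v+\psi(a'+\delta\ell_w)
\]
with known $a$ and $a'$. The outcomes $\ell_v,\ell_w\in\{0,1\}$ each have probability at least $q_0=e^{-2q}\min(1,q)^2$. They produce four values $y_0,\ y_0+\delta,\ y_1,\ y_1+\delta$ with $\|y_1-y_0\|\ge\tau\varrho$.

Three of these values are at mutual distance at least $2r$. If $\|y_1-y_0-\delta\|\ge2r$, take $y_0,\ y_0+\delta,\ y_1$. Otherwise $y_1+\delta$ is within $2r\le\varrho/2$ of $y_0+2\delta$, and by \eqref{delta} we may take $y_0,\ y_0+\delta,\ y_1+\delta$.

Two of the three are at distance at least $r$ from $x_{g_j}$. Integrate \eqref{mob} over the arc that joins them and avoids $x_{g_j}$. The corresponding values of $kg_j$ differ by an angle $\eta$ with
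\[
2r\tau\kappa\le\eta\le2\pi^3\kappa/r^2=1 .
\]
The conditional expectation therefore has modulus at most $1-2q_0\big(1-\cos(r\tau\kappa)\big)$.
\end{proof}

We now multiply this gain over many branches.

\begin{prop}\label{tails}
We have $\displaystyle\lim_{|k|\to\infty}\ \sup_\NN\big|\E e^{ik\psi(X)}\big|=0$.
\end{prop}

\begin{proof}
Fix an integer $m\ge1$ and let $D=mL$. If the height satisfies $n\le D$, we descend to a terminal vertex, and \eqref{unif} gives the bound $\exp(-2\tau^{D+1}|k|)$.

Let $n>D$, and let $v_1,\dots,v_I$ be the vertices at depth $D$, so that $2^m\le I\le2^D$. Condition on the $\ell_v$ at smaller depth. Then $\psi(X)=F(X_{v_1},\dots,X_{v_I})$. In each variable $F$ is a M\"obius map with $\lambda\ge\tau^{D+1}$, and the second derivatives of $F$ are bounded by a constant $C_D$.

From each $v_i$ descend separately, writing $X_{v_i}=g_i(Y_i)$, until $\lambda(g_i)\le|k|^{-3/4}$ or a terminal vertex is reached. Then
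\[
\lambda(g_i)\ge\tau|k|^{-3/4},\qquad i=1,\dots,I .
\]
Given the revealed variables, the $Y_i$ are independent and have laws in $\NN$. The expectations below are conditional on these variables.

\medskip\noindent\emph{Case I: some $Y_i$ is terminal.} Given the other $Y_j$, the angle $\psi(X)$ is the image of a uniform angle by a M\"obius map with $\lambda\ge\tau^{D+2}|k|^{-3/4}$. By \eqref{unif},
\[
\big|\E e^{ik\psi(X)}\big|\le\exp\big(-2\tau^{D+2}|k|^{1/4}\big).
\]

\noindent\emph{Case II: no $Y_i$ is terminal.} Then $\lambda(g_i)\le|k|^{-3/4}$ for every $i$. Put $a_i=g_i(x_{g_i}+\pi)$. Outside an event of probability at most $2^DQ(|k|^{-1/10})$, we have $\|Y_i-x_{g_i}\|>|k|^{-1/10}$ for all $i$. In that case \eqref{mob} gives
\[
\|X_{v_i}-a_i\|\le\pi^3|k|^{-3/4+1/5}=\pi^3|k|^{-11/20}.
\]
Let $k_i$ be an integer nearest to $k\,\partial_iF(a)$, where $a=(a_1,\dots,a_I)$. Outside the same event, Taylor's formula gives
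\[
\Big|e^{ik\psi(X)}-e^{ikF(a)}\prod_{i=1}^Ie^{ik_i(g_i(Y_i)-a_i)}\Big|\le C_D'\,|k|^{-1/10}.
\]
Since $|k_i|\ge\tau^{D+1}|k|-1/2$, we have $|k_i|\lambda(g_i)\ge1$ once $|k|$ is large in terms of $D$. By independence and Lemma \ref{gap},
\[
\big|\E e^{ik\psi(X)}\big|\le(1-c_0)^{2^m}+C_D'|k|^{-1/10}+2^{D+1}Q(|k|^{-1/10}).
\]

All these bounds are uniform over $\NN$. By Lemma \ref{diffuse}, the upper limit as $|k|\to\infty$ is at most $(1-c_0)^{2^m}$, and $m$ is arbitrary.
\end{proof}

No rate of decay is needed to pass from Proposition \ref{tails} to a Sobolev bound. We split the frequencies as in \cite{CGT,FPTT}.

\begin{prop}\label{sobolev}
The laws in $\NN$ have continuous densities, bounded by a common constant.
\end{prop}

\begin{proof}
For a law $\nu$ put $\hat\nu(k)=\int e^{ikx}\dd\nu$ and $\|\nu\|_{H^1}^2=\sum_k(1+k^2)|\hat\nu(k)|^2$. Let $M_n$ be the supremum of this norm over the members of $\NN$ of height at most $n$. It is finite: descending to a terminal vertex, \eqref{unif} gives $|\hat\nu(k)|\le\exp(-2\tau^n|k|)$.

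Since $\psi$ is a smooth diffeomorphism, there is $C_1\ge1$ such that $\|\psi_*\nu\|_{H^1}\le C_1\|\nu\|_{H^1}$. Let $\nu_v$ be the law of $X_v$. If $v$ has a single child $w$, then $\|\nu_v\|_{H^1}\le C_1\|\nu_w\|_{H^1}$. If $v$ has two children $w$ and $w'$, then
\[
|\hat\nu_v(k)|\le\big|\widehat{\psi_*\nu_w}(k)\big|\,\big|\widehat{\psi_*\nu_{w'}}(k)\big| .
\]
By Proposition \ref{tails}, there is $k_0$ such that the last factor is at most $\varepsilon=\frac12C_1^{-L}$ for $|k|>k_0$. For $|k|\le k_0$ we use $|\hat\nu_v(k)|\le1$. Hence
\[
\|\nu_v\|_{H^1}\le\varepsilon C_1\|\nu_w\|_{H^1}+C(k_0).
\]
In a tree of height at least $L$, the first vertex with two children has depth at most $L-1$. Therefore
\[
M_n\le\max\Big(M_L,\ \tfrac12M_{n-1}+C_1^{L-1}C(k_0)\Big),
\]
and $\sup_nM_n<\infty$. The embedding of $H^1$ in the continuous functions concludes the proof.
\end{proof}

\section{The Erd\H os--R\'enyi graph}\label{sec-ER}

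\begin{theoC}
Let $c>0$ and $J>0$. The Lee--Yang measure of $G(n,c/n)$ with constant coupling $J$ is the sum of a purely atomic measure of mass $1-s(c)$ and an absolutely continuous measure of mass $s(c)$.
\end{theoC}

\begin{proof}
The Poisson Galton--Watson tree is infinite with probability $s(c)$. There are countably many finite trees, so $\mu^{\rm fin}$ is purely atomic, with mass $1-s(c)$. By Lemma \ref{atoms}, it remains to show that for $c>1$ the measure $\mu^\infty$ is absolutely continuous on $\T\setminus\{\pm1\}$.

\medskip\noindent\emph{Step I: the leaves as independent disorder.} Call a vertex \emph{prolific} if it has infinitely many descendants. The children of a vertex are childless, prolific, or neither. The three types occur in independent Poisson numbers, and the vertex is prolific exactly when it has a prolific child.

Delete the childless children of all prolific vertices, and let $\mathcal G$ be the $\sigma$-field generated by the remaining tree. Given $\mathcal G$, the numbers $\ell_v$ of children deleted at the prolific vertices $v$ are independent Poisson variables of mean $q=ce^{-c}$.

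\medskip\noindent\emph{Step II: a subtree that branches regularly.} Put $p=s(c)/2$. Choose $K$ such that a binomial variable with parameters $K$ and $p/2$ is at least $2$ with probability at least $1/2$. On survival the generation sizes tend to infinity. So there is $m$ such that generation $m$ has at least $K$ vertices with probability at least $p$.

Observe the tree every $m$ generations. By induction on $j$, the observed tree contains a complete binary tree of height $j$ at its root with probability at least $p/2$. By K\"onig's lemma, the same holds for an infinite binary tree. Join the vertices of this binary tree by their paths in the original tree. We get an infinite subtree whose truncations at every depth are $L$-trees, with $L=2m$.

Since the generation sizes tend to infinity, almost surely on survival some vertex $u$ is the root of such a subtree $\mathcal S$. All vertices of $\mathcal S$ are prolific, so $u$ and $\mathcal S$ can be chosen in a $\mathcal G$-measurable way.

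\medskip\noindent\emph{Step III: the approximate density.} Take the ball of radius $n\geq1$ around $u$ in the original tree, rooted at $u$. Freeze to $1$ the spins at the vertices of $\mathcal S$ at distance $n$ from $u$. Let $\mu_u^{(n)}$ be the local measure of this system at $u$. By locality, $\mu_u^{(n)}\to\mu_u$ weakly.

Let $R_v$ be the ratio defined in Section \ref{sec-prel}, computed in the subtree below $v$. Summing over the spins of the children gives
\[
R_v=z\prod_{w\text{ child of }v}\varphi(R_w),
\]
with $R_v=0$ at frozen vertices. The map $\varphi$ preserves both the open disc and the circle. Hence $|R_u|<1$ on the closed disc, and $\mu_u^{(n)}$ has at $z=e^{i\omega}$ the density
\begin{equation}\label{dens}
\frac1{2\pi}\re\frac{1-R_u}{1+R_u}=\frac1{2\pi}\,\frac{1-|R_u|^2}{|1+R_u|^2}.
\end{equation}
Moreover, $|R_w|=1$ for $|z|=1$ and $w\notin\mathcal S$, and $R_w=z$ at an unfrozen leaf. At an unfrozen vertex $v\in\mathcal S$ we thus have
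\[
R_v=e^{i(\alpha_v+\delta\ell_v)}\prod_{w\in\mathcal S,\ w\text{ child of }v}\varphi(R_w),\qquad\delta=\psi(\omega).
\]
The angle $\alpha_v$ is determined by $\omega$, $n$, $\mathcal G$ and the $\ell_{v'}$ with $v'\notin\mathcal S$.

Now replace the value $0$ at the frozen vertices by independent uniform points of $\T$. The recursion becomes \eqref{rec}. The variable $e^{iX_u}$ is a holomorphic function of these boundary values on the closed polydisc, and its value at the origin is $R_u$. Given the whole tree, we therefore have $\E e^{ikX_u}=R_u^k$ for all $k\ge0$. This means that $X_u$ has the conditional density
\[
x\mapsto\frac1{2\pi}\,\frac{1-|R_u|^2}{|e^{ix}-R_u|^2},
\]
whose value at $x=\pi$ is \eqref{dens}. Such a relation between the zeros and the law of a cavity field is the basis of the numerical study \cite{MMNOS}. The average over boundary phases is the tree analogue of the Bernstein--Szeg\H o approximation.

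\medskip\noindent\emph{Step IV: conclusion.} Let $\omega$ range in a compact set that avoids $0$ and $\pi$. The homeomorphism $\psi$ fixes these two points, so \eqref{delta} holds with some $\varrho>0$.

Average \eqref{dens} over the $\ell_v$ with $v\in\mathcal S$. By \eqref{unif} we have $|R_u|\le\exp(-2\tau^n)$, so the average of the conditional densities is continuous. The average of \eqref{dens} is thus the value at $\pi$ of the continuous density of a law in $\NN$. By Proposition \ref{sobolev}, it is bounded uniformly in $n$, in $\omega$ and in the remaining randomness.

Letting $n\to\infty$, we see that $\E[\mu_u;\text{ survival}]$ has a locally bounded density on $\T\setminus\{\pm1\}$. If $F\subset\T\setminus\{\pm1\}$ is a Borel set of Lebesgue measure zero, then $\mu_u(F)=0$ almost surely on survival. By \eqref{harnack} the same is true of $\mu_o(F)$, and so $\mu^\infty(F)=0$.
\end{proof}

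\section{Singular couplings and open questions}\label{sec-open}

The constant in Proposition \ref{cube} diverges when the law of the couplings concentrates at a point. Theorem \ref{teo-lattice} therefore gives no information in the limit of vanishing disorder, and we do not settle the existence of the density for $\Z^d$ with constant coupling.

Two-valued couplings on $\Z^d$, and in particular pure bond dilution, are not covered either. Theorem \ref{teo-ER} shows that discrete disorder can produce a density. Its proof, however, uses the independence of the branches in \eqref{rec}, which is lost in the presence of cycles. By \eqref{harnack}, it would again be enough to treat one vertex in each infinite cluster.

Finally, our bounds degenerate at $\zeta=\pm1$, where we only know that $\mu^\infty$ has no atom. The behaviour of the density at $\zeta=1$ governs the phase transition in the physical field. It would be interesting to know whether, under the hypothesis of Theorem \ref{teo-bound}, the density is bounded near this point at all temperatures.

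\section{Appendix}

\begin{proof}[Proof of Lemma \ref{affine}]
Constants depend only on $N$, $M$ and the exponents involved. We use two standard facts on polynomials $H$ of degree at most $m$ on a unit cube. First,
\begin{equation}\label{neg}
\int|H|^{-\kappa}\le C\,(\max|H|)^{-\kappa},\qquad0<\kappa\le\frac1{2m}.
\end{equation}
In one variable this follows by factoring $H$ and applying H\"older's inequality, since $\int_0^1|x-a|^{-1/2}\dd x\le C(1+|a|)^{-1/2}$. In several variables one integrates one variable at a time, and bounds each maximum from below by the value at the corresponding coordinate of a global maximizer. Second, by compactness, the maximum modulus of a product of polynomials of bounded degree is comparable to the product of their maximum moduli.

Put $H=D_2\cdots D_k$, so that $\max|H|\ge c\,b^{k-1}$, and let $m=2Nk$, which bounds its degree. For $1\le j\le k$, let $A_j$ be the vector of coefficients of $P$ as a polynomial in $x_1,\dots,x_j$, and let
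\[
\Delta_j=\max_{(x_1,\dots,x_j)\in[0,1]^j}|H| .
\]
Both are bounded functions of $x_{j+1},\dots,x_N$. We prove by induction on $j$ that, for every $\gamma>0$,
\begin{equation}\label{ind}
\int_{[0,1]^j}\one_{\{|P|<\varepsilon\}}\dd x_1\cdots\dd x_j\le\frac{C_\gamma\,\varepsilon}{|A_j|\,\Delta_j^\gamma}.
\end{equation}
The right side is read as $+\infty$ when the denominator vanishes. Since $\Delta_j$ is bounded, it suffices to consider small $\gamma$.

For $j=1$, write $P=a_0+a_1x_1$. If $|a_1|\ge|a_0|/2$, the integral is at most $2\varepsilon/|a_1|$. Otherwise it vanishes unless $|a_0|<2\varepsilon$. In both cases it is at most $C\varepsilon/|A_1|$.

Let $j\ge2$. Write $A_{j-1}=A^0+x_jA^1$, so that $A_j=(A^0,A^1)$. If $\xi$ is the vector of multi-affine monomials in $x_1,\dots,x_{j-1}$, then $P=\langle\xi,A^0+x_jA^1\rangle$ and
\[
D_j=\langle\xi,A^0\rangle\langle\partial_1\xi,A^1\rangle-\langle\partial_1\xi,A^0\rangle\langle\xi,A^1\rangle .
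\]
Hence $\Delta_j\le C|A^0\wedge A^1|$.

Let $a$ be the minimum of $|A^0+xA^1|$ on $[0,1]$, attained at $x_*$. Then $|A^0\wedge A^1|\le a|A_j|$. Since $|A_j|$ is bounded, this gives $a\ge c\,\Delta_j|A_j|$. We also have
\[
|A^0+xA^1|^2\ge a^2+|A^1|^2(x-x_*)^2,\qquad|A_j|\le a+2|A^1| .
\]
Together these yield $|A_{j-1}|\ge c\,|A_j|\,(\Delta_j+|x_j-x_*|)$ for $x_j\in[0,1]$. So for every $\eta>0$
\begin{equation}\label{first}
\int_0^1|A_{j-1}|^{-1-\eta}\dd x_j\le C\,|A_j|^{-1-\eta}\Delta_j^{-\eta}.
\end{equation}
Next, fix $x_1,\dots,x_{j-1}$ at the coordinates of a point where the maximum $\Delta_j$ is attained. Then \eqref{neg} gives
\begin{equation}\label{second}
\int_0^1\Delta_{j-1}^{-\kappa}\dd x_j\le C\Delta_j^{-\kappa},\qquad0<\kappa\le\frac1{2m}.
\end{equation}

Choose $\gamma'>0$ so small that $\kappa=\gamma'(1+\eta)/\eta\le1/(2m)$. H\"older's inequality, \eqref{first} and \eqref{second} give
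\[
\int_0^1\frac{\dd x_j}{|A_{j-1}|\,\Delta_{j-1}^{\gamma'}}\le\frac C{|A_j|\,\Delta_j^{\eta+\gamma'}} .
\]
As $\eta$ and $\gamma'$ can be taken arbitrarily small, \eqref{ind} follows for $j$.

Finally, multiply \eqref{ind} for $j=k$ by $|A_k|=|P|_W$ and integrate over the remaining variables. Since $\Delta_k\ge|H|$, inequality \eqref{neg} bounds the result by $C\varepsilon\,b^{-(k-1)\gamma}$ for all small $\gamma$. As $b$ is bounded above, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diffuse}]
We use the argument of maximal atoms, familiar from products of random matrices \cite{Fu}. Let $\overline\NN$ be the closure of the set of pairs $(\delta,\nu)$, where $\nu$ is the law at the root of \eqref{rec} with parameter $\delta$. This set is compact for weak convergence. It suffices to show that no $\nu$ occurring in $\overline\NN$ has an atom.

Let $\pi_\delta$ be the law of $\delta\ell$, where $\ell$ is a Poisson variable of mean $q$. Every $(\delta,\nu)\in\overline\NN$ admits a representation
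\begin{equation}\label{repr}
\nu=\pi_\delta*\nu',\qquad\nu'=\vartheta*\psi_*\nu_1,\qquad(\delta,\nu_1)\in\overline\NN,
\end{equation}
with a probability measure $\vartheta$. For positive height this is \eqref{rec}, and for height zero one takes $\vartheta$ uniform. It extends to the closure by compactness.

Suppose that the supremum $a$ of the masses of atoms over $\overline\NN$ is positive. It is attained, by upper semicontinuity. For a measure $\nu$, let $A(\nu)$ be the set of its atoms of mass $a$. It has at most $1/a$ elements.

In \eqref{repr} the atoms of $\nu'$ have mass at most $a$, and every value of $\ell$ has positive probability. So $x\in A(\nu)$ if and only if $x-j\delta\in A(\nu')$ for all $j\ge0$. It follows that $A(\nu)\subset A(\nu')$, and that the finite set $A(\nu)$ is invariant under the rotation by $\delta$. This holds for every member of $\overline\NN$.

Choose $(\delta,\nu)$ for which $A(\nu)$ has the largest cardinality, and put $A=A(\nu_1)$. For $x\in A(\nu)$ we have
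\[
a=\int\psi_*\nu_1(\{x-y\})\dd\vartheta(y).
\]
Hence $A(\nu)-y\subset\psi(A)$ for $\vartheta$-almost every $y$, and by maximality these sets are equal. So $A$ and $\psi(A)$ are nonempty and invariant under the rotation by $\delta\ne0$. Consequently
\[
0=\sum_{x\in A}\big(\cos\psi(x)-\cos x\big)=\sum_{x\in A}\frac{2t\sin^2x}{1+t^2+2t\cos x},
\]
which forces $A\subset\{0,\pi\}$. But by \eqref{delta}, $A$ contains three distinct points $x$, $x+\delta$, $x+2\delta$. This is a contradiction.
\end{proof}

\end{document}
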